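\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\Large\bf The point charge limit of the Pauli--Fierz model\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We remove the ultraviolet cutoff from the Pauli--Fierz model of a spinless charge in two space dimensions. For every value of the charge, with no infrared cutoff and no dipole approximation, the Hamiltonian minus an explicit constant converges to a self-adjoint operator that is bounded below. In a confining potential this operator has a unique ground state. The associated Gibbs measures on Brownian currents also converge, extend to the whole time line, and are singular to Wiener measure on every interval. The proof combines a supermartingale stability bound with a resampling argument on path space.
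\end{abstract}

\section{Motivations and outline}

When a quantum particle interacts with a free Bose field, the field can be integrated out of the Feynman--Kac formula. What remains is a self-interacting Brownian path, with law
\begin{equation}\label{gibbs}
d\mu=Z^{-1}e^{-U(X)}\,d\W(X),
\end{equation}
where $\W$ is Wiener measure. The energy $U$ makes sense only after the charge has been smeared over some length $\eps$. Taking the point charge limit $\eps\to0$ is the basic renormalization problem for these models. What is known depends on the type of energy.

\medskip\noindent
I. Double Riemann integrals
\begin{enumerate}
\item[(1)] \emph{Nelson's model.} Nelson \cite{Ne} showed that subtracting a divergent constant from the Hamiltonian is enough. Proofs on path space are in \cite{GHL,MM}, and ground states are studied in \cite{HM}. The renormalized energy converges as a random variable, so the limit of (\ref{gibbs}) has a density.
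\item[(2)] \emph{Edwards' polymer.} In three dimensions the variance of the energy diverges as well as its mean. Westwater \cite{We} and Bolthausen \cite{Bo} nevertheless constructed the limit measure.
\end{enumerate}

\noindent
II. Double stochastic integrals
\begin{enumerate}
\item[(1)] \emph{Extended charges.} Minimal coupling to the quantized Maxwell field, the Pauli--Fierz model, gives a double stochastic integral. Gubinelli and L\H{o}rinczi \cite{GL} set up Gibbs measures on Brownian currents for such energies and constructed them on the whole line at weak coupling. Betz and Hiroshima \cite{BH} obtained infinite volume limits at any coupling. For ground states see \cite{GLL}. In all these works $\eps$ is fixed, and \cite{GL} names the point charge limit as an open problem.
\item[(2)] \emph{Point charges in three dimensions.} The limit can be taken in the dipole approximation, where the equations are linear \cite{BNP}. For the full model Lieb and Loss \cite{LL} showed that perturbation theory misses the order of the self-energy. Futakuchi \cite{F1,F2} recently found its asymptotics, and proved that at fixed charge the effective mass diverges with the cutoff for every choice of positive bare mass. The usual renormalization therefore fails.
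\item[(3)] \emph{Amperean area.} For planar Brownian motion and a static logarithmic kernel, Sauzedde \cite{Sa} proved that the centred energy converges in $L^2$ and has some exponential moments. This kernel is less singular than the one below.
\end{enumerate}

In one dimension there are no transverse photons. This leaves the plane, where we solve the problem. The Hamiltonian is
\begin{equation}\label{PF}
H_\eps=\tfrac12\big(-i\nabla-\sqrt\lambda\,A_\eps(x)\big)^2+V(x)+H_{\rm f},\qquad x\in\R^2,
\end{equation}
where $\lambda>0$ is the square of the charge. The field $A_\eps$ carries the form factor $\chi(\eps|k|)$, $0<\eps\le1$. Here $\chi$, the \emph{profile}, is a real even Schwartz function with $\chi(0)=1$. The energy in (\ref{gibbs}) is
\[
U=\frac\lambda2\int_0^T\!\!\int_0^T dX_t\cdot W_\eps(X_t-X_s,t-s)\,dX_s,
\]
\[
W_\eps(x,t)=\int\chi(\eps|k|)^2e^{ik\cdot x-|k||t|}P_k\,\nu(dk),\qquad
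P_k=1-\frac{k\otimes k}{|k|^2},\qquad \nu(dk)=\frac{dk}{8\pi^2|k|}.
\]
At $\eps=0$ the kernel has a Coulomb singularity. We subtract the constant
\begin{equation}\label{kappa}
\kappa_\eps=\frac\lambda2\tr W_\eps(0,0)-\frac{\lambda^2}2\int_0^1g_\eps(s)\,ds,\qquad g_\eps(s)=\E\,|W_\eps(X_s,s)|^2,
\end{equation}
in which both terms diverge.

We prove that for every $\lambda$ the operators $H_\eps-\kappa_\eps$ are uniformly bounded below and converge in strong resolvent sense, and that the measures (\ref{gibbs}) converge together with their currents (Theorem \ref{main}). Neither mass nor charge is renormalized. For confining $V$ the limit operator has a unique ground state (Theorem \ref{ground}), and the limit measure extends to the whole time line (Theorem \ref{line}). The limit is not free: different charges give mutually singular measures (Theorem \ref{singular}). As far as we know, this is the first construction of a point charge minimally coupled to the quantized radiation field without the dipole approximation. We do not treat spin, several particles, or DLR equations for the limit.

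There are three difficulties.
\begin{enumerate}
\item[(1)] The centred energy has no limit, and two pieces of path interact with either sign. We bound its negative exponential moments by writing the energy as an integral of squares and truncating each square, so that its exponential is dominated by a supermartingale.
\item[(2)] This bound diverges with the cutoff. We use it only to discard events of very small Wiener probability. Two nearby cutoffs are then compared directly, by resampling short pieces of the path.
\item[(3)] A lower bound on the operator concerns arbitrarily long times. We show that the ground state energy is already visible at times of order a small power of $1/\eps$.
\end{enumerate}

Section 2 contains estimates under Wiener measure, and Section 3 relates the operator to the path measures. The limit is constructed in Section 4. Its ground state, long time behaviour and singularity are the subject of Section 5.

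\section{Double stochastic integrals}
\subsection{Kernels and energies}

Let $X$ be planar Brownian motion started at $0$. The symbols $\E$ and $\|\cdot\|_p$ refer to its law $\W$. Matrices carry the Hilbert--Schmidt norm.

A \emph{dispersion} is a radial measurable function with $0<\omega(k)\le|k|+1$ for $k\ne0$. A \emph{multiplier} on $[0,T]$ is a bounded real function $m(r,t,s)$, smooth and rapidly decreasing in $r>0$ and symmetric in $t,s$. It may depend on each of $t,s$ only through the half of $[0,T]$ containing it; this will let us compare two semigroups. Put
\[
W_m(x,t,s)=\int m(|k|,t,s)\,e^{ik\cdot x-\omega|t-s|}P_k\,\nu(dk),\qquad dj_t(k)=e^{ik\cdot X_t}P_k\,dX_t .
\]
For intervals $I,J\subset[0,T]$ define
\[
u^I_t=\int\nu(dk)\,e^{ik\cdot X_t}\int_{I\cap[0,t]}m\,e^{-\omega(t-s)}\,\overline{dj_s(k)},\qquad M_m(J,I)=\int_Ju^I_t\cdot dX_t .
\]
The \emph{centred energy} is $M_m=M_m([0,T],[0,T])$, and the \emph{energy} is $U_m=M_m+\frac12\int_0^T\tr W_m(0,t,t)\,dt$. If $m=a(r,t)a(r,s)$, It\^o's formula gives
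\begin{equation}\label{square}
U_m=\int\nu(dk)\,\omega\int_0^\infty d\theta\,\Big|\int_0^{T\wedge\theta}a(|k|,s)\,e^{-\omega(\theta-s)}dj_s(k)\Big|^2\ \ge0 .
\end{equation}

Since $P_kk=0$, forward and backward It\^o integrals against $dj(k)$ coincide. In terms of the Brownian motion $\hat X_v=X_t-X_{t-v}$ we therefore have
\begin{equation}\label{back}
u_t^I=\int_0^t1_I(t-v)\,W_m(\hat X_v,t,t-v)\,d\hat X_v .
\end{equation}
By two applications of the It\^o isometry, $\E[M_m(J,I)M_{m'}(J',I')]$ is the integral over $t\in J\cap J'$, $s\in I\cap I'$, $s<t$ of
\begin{multline}\label{cov}
\E\tr[W_mW_{m'}](X_{t-s},t,s)=\iint m(|k|,t,s)\,m'(|k'|,t,s)\tr(P_kP_{k'})\\
\times e^{-(t-s)(|k+k'|^2/2+\omega(k)+\omega(k'))}\,\nu(dk)\nu(dk').
\end{multline}
If $I$ precedes $J$ and each lies in one half, then
\begin{equation}\label{product}
M_m(J,I)=\int\nu(dk)\,m\int_Je^{-\omega t}dj_t(k)\cdot\int_Ie^{\omega s}\,\overline{dj_s(k)} .
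\end{equation}
Time reversal preserves the form of (\ref{product}) and exchanges the roles of $I$ and $J$.

\begin{definition}\label{class}
For $\Lambda\ge3$ and $0\le L\le\Lambda$ let $b(r)=\min\{1,r/L,(\Lambda/r)^8\}$, the middle entry being omitted if $L=0$. We write $m\in\M(L,\Lambda)$ if
\[
|(r\partial_r)^im|\le B\,b(r),\qquad 0\le i\le8 .
\]
We call $m=a(r,t)a(r,s)$ a \emph{square with cutoff $\Lambda$} if $a$ satisfies these bounds with $L=0$. In both cases we require that either $\omega=|k|$, or that $m$ vanishes for $r\le4$ and $\omega=|k|-\gamma$ for $|k|\ge4$, with $\gamma\in\{1,2\}$.
\end{definition}

Constants may depend on $B$. Fix a real $\phi\in C_c^\infty((\frac12,2))$ with $\sum_{R\in2^{\mathbb Z}}\phi(r/R)^2=1$. Let $W_R$ be the kernel of $\phi(r/R)^2m$. Integration by parts in $k$ gives, for $m\in\M(L,\Lambda)$,
\begin{equation}\label{WR}
|W_R(x,t,s)|\le C\,b(R)\,R\,(1+R|x|)^{-8}e^{-R|t-s|/8}.
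\end{equation}
Summing over $R$ we get, uniformly in $\Lambda$,
\begin{equation}\label{Wbound}
|W_m(x,t,s)|\le\frac{C}{|x|+|t-s|},\qquad \E|W_m(X_{t-s},t,s)|^2\le C|t-s|^{-3/2}.
\end{equation}

\subsection{Moment estimates}

We use the Burkholder--Davis--Gundy (BDG) inequality, with constant $C\sqrt p$ for continuous martingales and $Cp$ for discrete ones. We also use Khasminskii's lemma \cite{Si}: if $u\ge0$ and $\sup_x\E\int_0^\ell u(x+X_v)dv\le\beta$, then the $n$th moment of $\int_0^\ell u(X_v)dv$ is at most $n!\beta^n$. It will be applied with
\begin{equation}\label{occ}
\sup_x\E\int_0^\ell R^2(1+R|x+X_v|)^{-3}dv\le C\int_0^\ell\min(R^2,v^{-1})\,dv\le C\log(1+R^2\ell).
\end{equation}
The letter $D$ stands for any quantity bounded by $C\big(p(2+T)\log\Lambda\big)^C$.

\begin{lemma}\label{moments}
Let $m\in\M(L,\Lambda)$ and $p\ge2$.
\begin{enumerate}
\item[(1)] $\|M_m(J,I)\|_p\le D|J|^{1/2}$. If $I$ precedes $J$, also $\|M_m(J,I)\|_p\le D|I|^{1/2}$.
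\item[(2)] If $L\ge1$ and $I$ precedes $J$, then $\|M_m(J,I)\|_p\le DL^{-1/2}$.
\item[(3)] If $L\ge1$ and $\zeta$ is the conditional expectation of $M_m(I,I)$ given the increment of $X$ across $I$, then $\|\zeta\|_p\le DL^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{back}), (\ref{WR}), (\ref{occ}) and BDG, the contribution of $W_R$ to $u_t^I$ has $L^p$ norm at most
\[
Cp\,b(R)\,e^{-R\operatorname{dist}(t,I)/8}\log^{1/2}(1+R^2T).
\]
Apply BDG again. The time integral contributes $|J|^{1/2}$ in general, and $CR^{-1/2}$ if $I$ precedes $J$. Summing over $R$ gives (2) and the first part of (1). The second part of (1) follows by time reversal.

For (3), shift time so that $I=[0,\tau]$, and let $f\in C_c^\infty(\R^2)$. Integrate by parts on Wiener space, first with respect to $X$ and then, using (\ref{back}), with respect to $\hat X$:
\[
\E[M_m(I,I)f(X_\tau)]=\int_0^\tau dv\int_v^\tau dt\;\E\tr\big[W_m(X_v,t,t-v)\nabla^2f(X_\tau)\big].
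\]
Let $Z=(X_\tau-X_v)/\sqrt{\tau-v}$. Gaussian integration by parts replaces $\nabla^2f$ by $(Z\otimes Z-1)f/(\tau-v)$, and the $t$ integral cancels the denominator. By (\ref{WR}), $|W_m|\le CL^{-1/4}|x|^{-5/4}$. Hence
\[
|\zeta|\le CL^{-1/4}\int_0^\tau\E\big[|X_v|^{-15/8}\,\big|\,X_\tau\big]^{2/3}\,\E\big[1+|Z|^6\,\big|\,X_\tau\big]^{1/3}dv .
\]
Given $X_\tau$, the vector $X_v$ is Gaussian with variance $v(\tau-v)/\tau$. Since $15/8<2$, the first factor is at most $C(v(\tau-v)/\tau)^{-5/8}$. The second has $L^p$ norm at most $Cp$. Thus $\|\zeta\|_p\le Cp\,\tau^{3/8}L^{-1/4}$.
\end{proof}

\section{The Pauli--Fierz operator and its path measures}
\subsection{Feynman--Kac formula}

The potential $V$ is always continuous and bounded below, and we normalize it so that $V\ge0$. We call it \emph{confining} if $V(x)\ge c|x|^2-C$ for some $c>0$.

Write the photon Fock space as $L^2(Q)$, with vacuum $\Omega=1$ and number operator $N$. In this representation the vector potential $A$ is the centred Gaussian field with covariance $\int e^{ik\cdot(x-y)}P_k\,\nu(dk)$. For a form factor $a$, the field $A_a=a(|\nabla|)A$ is almost surely smooth and divergence free. On $L^2(\R^2\times Q)$ let
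\begin{equation}\label{Hgen}
H=\big[\tfrac12(-i\nabla-A_a(x))^2+V\big]+d\Gamma(\omega).
\end{equation}
The bracket is a direct integral of magnetic Schr\"odinger operators, and the sum is a form sum. We write $E=\inf\operatorname{Spec}H$. The operator (\ref{PF}) is the case $a=\sqrt\lambda\,\chi(\eps\,\cdot)$, $\omega=|k|$.

Let $\A_t$ be the stationary Gaussian Markov process with semigroup $e^{-t\,d\Gamma(\omega)}$. For vectors $\Phi,\Psi$ let $\pi_T[\Phi,\Psi]$ be the complex measure on paths $(x+X_t)_{t\le T}$ whose density with respect to $dx\,d\W$ is
\begin{equation}\label{FK}
e^{-\int_0^TV(x+X_t)dt}\;\E_\A\Big[\overline{\Phi(x,\A_0)}\,e^{-i\int_0^T\A_a(x+X_t,t)\cdot dX_t}\,\Psi(x+X_T,\A_T)\Big].
\end{equation}
The Feynman--Kac formula \cite{H1} says that its total mass is $\la\Phi,e^{-TH}\Psi\ra$. It follows, in any dimension, from the Feynman--Kac--It\^o formula \cite{Si} and the Trotter--Kato product formula for form sums; the time-discretized stochastic integrals converge by the It\^o isometry. By the Markov property, a product of semigroups with different form factors is given by the same formula with a time dependent $a$.

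Given $X$, the stochastic integral in (\ref{FK}) is Gaussian with variance $2U$, where $U$ is (\ref{square}). An \emph{exponential vector} is a vector $f\otimes e^{A(h)}$ with $f\in C_c(\R^2)$, $h$ real and $\hat h\in C_c^\infty(\R^2\setminus\{0\})$. These vectors are total. For two of them the density (\ref{FK}) equals
\begin{gather}
c_T\,\overline{f(x)}f'(x+X_T)\exp\Big(-\int_0^TV(x+X_t)dt-U-i\,\Xi(x)\Big),\label{expo}\\
\Xi(x)=\int\nu(dk)\,e^{ik\cdot x}\int_0^Ta(|k|,t)\big(e^{-\omega t}\hat h(k)+e^{-\omega(T-t)}\hat h'(k)\big)\cdot dj_t(k).\nonumber
\end{gather}
Here $\Xi$ is real and $c_T=\la e^{A(h)},e^{-T\,d\Gamma(\omega)}e^{A(h')}\ra$.

Let $P$ be the projection onto $L^2(\R^2)\otimes\Omega$, and put $K(T)=Pe^{-TH}P$. Then
\begin{equation}\label{K}
K(T)f(x)=\E\big[e^{-\int_0^TV(x+X_t)dt-U}f(x+X_T)\big].
\end{equation}
Fix a smooth $f_0>0$ of norm one with $\int(|\nabla f_0|^2+Vf_0^2)<\infty$, and set $\Phi_0=f_0\otimes\Omega$. In the next lemma, (2) rests on an observation of Hiroshima \cite{H2}, and (3) is a form of Davies' method \cite{Da}.

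\begin{lemma}\label{basic}
\begin{enumerate}
\item[(1)] $E=-\lim_{T\to\infty}T^{-1}\log\la f_0,K(T)f_0\ra$.
\item[(2)] After conjugation by $i^N$, the semigroup $e^{-TH}$ preserves positivity. The total variation of $\pi_T[\Phi,\Psi]$ is at most $e^{-TE}\|\Phi\|\|\Psi\|$.
\item[(3)] Let $\varphi(x,t)$ be a bounded Lipschitz real vector field, smooth and divergence free in $x$. The integral of $\exp(\int\varphi\cdot dX-\frac12\int|\varphi|^2dt)$ against $\pi_T[\Phi,\Psi]$ has modulus at most $e^{-TE}\|\Phi\|\|\Psi\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (\ref{expo}), $\la\Phi,e^{-TH}\Phi\ra\le C_\Phi\la\Phi_0,e^{-TH}\Phi_0\ra$ for all $T$ and all exponential vectors. These are total, so $E$ is the bottom of the spectral measure of $\Phi_0$.

(2) Conjugation by $i^N$ commutes with the embeddings at times $0$ and $T$. It turns the phase in (\ref{FK}) into a Cameron--Martin shift times a positive weight. So for each path the operator between $\Phi$ and $\Psi$ preserves positivity. The modulus of (\ref{FK}) is thus at most the density for the absolute values of $\Phi$ and $\Psi$, taken in the conjugated representation. Now integrate.

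(3) Suppose first that $\varphi$ does not depend on $t$. The operators $H-z\,\varphi\cdot(-i\nabla-A_a)$ form an entire family of type (B), so their semigroups are entire in $z$ \cite{Ka}. For real $z$ the Feynman--Kac formula holds with the extra factor $\exp(-iz\int\varphi\cdot dX+\frac{z^2}2\int|\varphi|^2)$. Hence it holds at $z=i$. There the real part of the form is that of $H$, so the semigroup has norm at most $e^{-TE}$. Products of such semigroups cover step functions of $t$, and the general case follows by approximation.
\end{proof}

\subsection{Overlap with the vacuum}

Let $\psi_T=e^{-TH}\Phi_0/\|e^{-TH}\Phi_0\|$, and write $\la\cdot\ra_T$ for expectation in this state. By Lemma \ref{basic}(1), $\la H\ra_T$ decreases to $E$. Let $\rho_T$ be $\pi_{2T}[\Phi_0,\Phi_0]$, normalized and shifted to the time interval $[-T,T]$. For a radial set $S$ of momenta let $N_S$ count the photons in $S$, and put
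\[
\Gamma_S=\int_Sa^2\,j^+(k)\cdot\overline{j^-(k)}\,\nu(dk),\qquad j^\pm(k)=\int_{0\le\pm t\le T}e^{-\omega|t|}dj_t(k).
\]
The following use of Jensen's inequality is adapted from the scalar case \cite{Sp,BHLMS}.

\begin{lemma}\label{overlap}
We have $\la N_S\ra_T=-\E_{\rho_T}\Gamma_S$. With $\bar n=\liminf_{T\to\infty}\la N\ra_T$,
\begin{equation}\label{ov}
e^{-\bar n-\ell E}\le\|K(\ell)\|\le e^{-\ell E}\qquad\text{for all }\ell>0 .
\end{equation}
If (\ref{ov}) holds with a finite $\bar n$ and $K(1)$ is compact, then $E$ is an eigenvalue and $\Phi_0$ is not orthogonal to its eigenspace.
\end{lemma}

\begin{proof}
Inserting $e^{-sN_S}$ at time $0$ multiplies by $e^{-s}$ the covariance, across time $0$, of the modes in $S$. Therefore
\[
\la e^{-sN_S}\ra_T=\E_{\rho_T}\exp\big((1-e^{-s})\Gamma_S\big).
\]
The modified energy $U-(1-e^{-s})\Gamma_S$ is still half a variance, hence nonnegative. So we may differentiate at $s=0$, which gives the first claim. Taking $S=\R^2$ and $s\to\infty$, Jensen's inequality gives $\|P\psi_T\|^2\ge e^{-\la N\ra_T}$. Next,
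\[
\|P\psi_T\|^2\le\|Pe^{-\ell H/2}\|^2\,\|e^{\ell H/2}\psi_T\|^2=\|K(\ell)\|\,\|e^{\ell H/2}\psi_T\|^2 .
\]
The last factor tends to $e^{\ell E}$ by Lemma \ref{basic}(1). This proves (\ref{ov}).

If $K(1)$ is compact, so is $e^{-H/2}P$. Then $e^{\ell E}K(\ell)$ converges in norm to $P1_{\{E\}}(H)P$. This limit is nonzero by (\ref{ov}), and it preserves positivity by (\ref{K}). It therefore cannot annihilate the strictly positive function $f_0$.
\end{proof}

\section{Existence of the point charge limit}

Write $\mu_{\eps,T}$ and $Z_{\eps,T}$ for the measure and the partition function in (\ref{gibbs}).

\begin{theorem}\label{main}
Let $\lambda>0$ be arbitrary and let $\kappa_\eps$ be given by (\ref{kappa}). As $\eps\to0$ the following limits exist, and none depends on the profile $\chi$.
\begin{enumerate}
\item[(1)] For every continuous $V$ that is bounded below, $H_\eps-\kappa_\eps$ is bounded below uniformly in $\eps$ and converges in strong resolvent sense to a self-adjoint operator $H_*$.
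\item[(2)] For every $T>0$, $e^{T\kappa_\eps}Z_{\eps,T}\to Z_T\in(0,\infty)$, and $\mu_{\eps,T}$ converges weakly to a probability measure $\mu_T$ on $C([0,T],\R^2)$.
\item[(3)] The convergence in (2) holds jointly with any finite family of currents $\int_0^T\varphi(X_t,t)\cdot dX_t$ with $\varphi$ bounded and Lipschitz. Under $\mu_T$ the currents are the almost sure limits of their dyadic It\^o sums.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (2) and (3) are contained in Proposition \ref{finite}, and part (1) in Propositions \ref{lower} and \ref{strong}. These rest on the two estimates that we prove first.
\end{proof}

\subsection{Stability}

\begin{proposition}\label{stab}
If $m$ is a square with cutoff $\Lambda$, then $\log\E e^{-M_m}\le C(1+T)\log^6\Lambda$.
\end{proposition}

\begin{proof}
\emph{One scale: a supermartingale.} Fix a dyadic $R\ge2$ and a number $c\ge1$. Let $U$ and $M$ belong to the multiplier $c\,\phi(r/R)^2m$. For $y=(x,\theta)\in\R^3$ write $d'y=R^3dy$ and
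\[
\sigma_t(y)=\frac{1_{\theta>t}\sqrt c}{4\pi^2R^{3/2}}\int\Big(\frac{\omega}{|k|}\Big)^{1/2}\phi(|k|/R)\,a(|k|,t)\,e^{ik\cdot(x-X_t)-\omega(\theta-t)}P_k\,dk .
\]
Put $z_t(y)=\int_0^t\sigma_s(y)\,dX_s$. By (\ref{square}) and Plancherel's theorem,
\[
U=\frac12\int|z_T|^2d'y,\qquad \E U=\frac12\int_0^T\!\!\int|\sigma_t|^2d'y\,dt .
\]
Let $w(y)=(1+|y|^2)^{-3}$ and $w_t(y)=w(R(x-X_t),R(\theta-t))$. As in (\ref{WR}), $|\sigma_t|^2\le\alpha Rw_t^2$ with $\alpha=Cc\,b(R)^2$. Set $v_t=\alpha R\int_0^tw_s\,ds$, so that $|\sigma_t|^2\le\dot v_tw_t\le\dot v_t$.

We truncate $|z|^2/2$ to $q(z)=|z|^2/(2+2|z|^2)$. Direct computation gives
\[
q\le\tfrac12,\qquad q+2q^2\le\tfrac12|z|^2,\qquad|\nabla q|^2\le2q,\qquad\nabla^2q\ge1-12q .
\]
With $C_1=12+4\int w$ define
\[
F(z,v)=\big(1+\min(C_1v,1)\big)\,q(z)+C_1^2\int_0^v\min(s,1)\,ds .
\]
Then
\begin{equation}\label{Fprop}
|\nabla_zF|^2\le8q,\quad\nabla_z^2F\ge1-24q,\quad\partial_vF\ge C_1q,\quad F\le\tfrac12|z|^2+C_2\min(v,v^2).
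\end{equation}
For the last bound use $\min(C_1v,1)\,q\le2q^2+\min(C_1v,1)^2$.

Apply It\^o's formula to $\int F(z_t,v_t)\,d'y$, and call its martingale part $Y_t$. By (\ref{Fprop}) the drift is at least
\[
\frac12\int|\sigma_t|^2d'y+(C_1-12)\int q(z_t)\dot v_t\,d'y .
\]
By the Cauchy--Schwarz inequality,
\[
\frac12\frac{d\la Y\ra_t}{dt}\le\frac12\Big(\int|\nabla_zF|\sqrt{\dot v_tw_t}\,d'y\Big)^2\le(C_1-12)\int q(z_t)\dot v_t\,d'y .
\]
With $\Sigma=\int\min(v_T,v_T^2)\,d'y$, the last bound in (\ref{Fprop}) now gives $M+C_2\Sigma\ge Y_T+\frac12\la Y\ra_T$. Hence $\E e^{-M-C_2\Sigma}\le1$, and
\begin{equation}\label{half}
\E e^{-M/2}\le\big(\E e^{C_2\Sigma}\big)^{1/2}.
\end{equation}

\emph{One scale: the occupation term.} For $n\ge0$ put $\ell_n=2^n/R$ and
\[
O^n_s=\int_0^{\ell_n}R^2(1+R|X_{s+v}-X_s|)^{-3}dv .
\]
Since $w*w\le Cw$ and $w(x,t)\le C(1+|x|)^{-3}(1+|t|)^{-3}$,
\[
C_2\Sigma\le C_2\int v_T^2\,d'y\le C_3\alpha^2\sum_{n\ge0}8^{-n}\int_0^TO^n_s\,ds .
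\]
Apply H\"older's inequality with exponents $2^{n+1}$. For fixed $s$ the variables $O^n_{s+i\ell_n}$, $i\ge0$, are independent, so Jensen's inequality in $s\in[0,\ell_n]$ gives
\[
\log\E e^{C_2\Sigma}\le\sum_{n\ge0}2^{-n-1}\lceil T/\ell_n\rceil\log\E\exp\big(2C_3\alpha^24^{-n}\ell_nO^n_0\big).
\]
If $\alpha^2R^{-1}\log R$ is below a small constant, Khasminskii's lemma and (\ref{occ}) bound the last logarithm by $C\alpha^24^{-n}\ell_n(n+1)\log R$ for every $n$. The sum is then at most $C\alpha^2(1+T)\log R$. Otherwise $R\le C\alpha^2\log R$, and
\[
\Sigma\le\int v_T\,d'y=C\alpha RT\le C\alpha^3T\log R .
\]
In either case (\ref{half}) yields
\begin{equation}\label{onescale}
\log\E e^{-M/2}\le C(1+T)(\alpha^2+\alpha^3)\log R .
\end{equation}

\emph{Sum over scales.} By (\ref{square}), the scales $R\le1$ together contribute at least $-CT$ to $M_m$. For $R=2^j$, $j\ge1$, use H\"older's inequality with exponents $j(j+1)$, and (\ref{onescale}) with $c=2j(j+1)$. The result is at most $C(1+T)\sum_jj^5b(2^j)^4\le C(1+T)\log^6\Lambda$.
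\end{proof}

For a convex combination $m$ of squares let $\mu_m$ be the measure with density $\varrho=e^{-M_m}/\E e^{-M_m}$, and let $\E_m$ be its expectation.

\begin{corollary}\label{transfer}
If the squares have cutoff $\Lambda$, then $\E_m|Y|\le3\|Y\|_p$ for every random variable $Y$, with $p=C(1+T)\log^6\Lambda$.
\end{corollary}

\begin{proof}
We have $\E e^{-M_m}\ge1$ by Jensen's inequality. By H\"older's inequality and Proposition \ref{stab}, $\E e^{-2M_m}\le e^p$. Interpolation between $L^1$ and $L^2$ gives $\|\varrho\|_{p/(p-1)}\le\|\varrho\|_2^{2/p}\le e$.
\end{proof}

\subsection{Comparison of cutoffs by resampling}

Let $\G_n$ be the $\sigma$-field generated by the values of $X$ at multiples of $T2^{-n}$, and let $\|\cdot\|_{\G_n}$ denote total variation on it. Put
\[
\delta(m)=\log\E e^{-M_m}-\tfrac12\E M_m^2 .
\]
The next proof uses an exchangeable pair in the manner of Stein \cite{St}. Interpolation in the cutoff also underlies the polymer construction in \cite{Bo}.

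\begin{proposition}\label{compare}
Let $m_0,m_1$ be squares with cutoff $\Lambda$, and let $m_1-m_0\in\M(L,\Lambda)$. If $n\ge1$ and $2^{6n}\le L$, then
\[
|\delta(m_1)-\delta(m_0)|+\|\mu_{m_1}-\mu_{m_0}\|_{\G_n}\le C\big((2+T)\log\Lambda\big)^CL^{-1/12}.
\]
\end{proposition}

\begin{proof}
We may take $n$ maximal. Let $m=(1-\theta)m_0+\theta m_1$, $M=M_m$ and $\xi=M_{m_1-m_0}$. Take $p$ from Corollary \ref{transfer}. We claim that for $\G_n$-measurable $F$ with $|F|\le1$,
\begin{equation}\label{stein}
\big|\E_m\big[F\,(\xi+\E[\xi M])\big]\big|\le DL^{-1/12}.
\end{equation}
This suffices, because $\partial_\theta\delta(m)=-\E_m\xi-\E[\xi M]$ and $\partial_\theta\E_mF=-\E_m[F\xi]+\E_mF\,\E_m\xi$.

\emph{Blocks.} Divide $[0,T]$ into $2^n$ equal intervals $I_i$. Let $I_i^-$ and $I_i^+$ be the parts of $[0,T]$ before and after $I_i$. Put
\[
M_i=M_m(I_i,I_i),\qquad M_i^-=M_m(I_i,I_i^-),\qquad M_i^+=M_m(I_i^+,I_i).
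\]
Let $\xi_i=M_{m_1-m_0}(I_i,I_i)$ and $\zeta_i=\E[\xi_i|\G_n]$. By Lemma \ref{moments}(2),(3),
\begin{equation}\label{diag}
\Big\|\xi-\sum_i(\xi_i-\zeta_i)\Big\|_p\le D\,2^nL^{-1/4}.
\end{equation}
By (\ref{cov}), $\E[\xi_iM]=\E[\xi_iM_i]$. So the same lemma gives
\begin{equation}\label{means}
\Big|\E[\xi M]-\sum_i\E[(\xi_i-\zeta_i)M_i]\Big|\le D\,2^nL^{-1/4}.
\end{equation}

\emph{Resampling.} Enlarge the probability space. For each $i$, conditionally independently, let $X^i$ be obtained from $X$ by replacing its piece on $I_i$ with a fresh Brownian bridge having the same endpoints. A prime on a quantity with index $i$ means evaluation at $X^i$. Then
\[
\Delta_i:=M(X^i)-M(X)=(M_i'-M_i)+(M_i^{-\prime}-M_i^-)+(M_i^{+\prime}-M_i^+).
\]
The pair $(X,X^i)$ is exchangeable. Both $F$ and
\[
\big(1-\tanh(\Delta_i/2)\big)\,e^{-M(X)}=\frac{2}{e^{M(X)}+e^{M(X^i)}}
\]
are symmetric under the exchange, while $\xi_i-\xi_i'$ is antisymmetric. Also $\E[\xi_i'|X]=\zeta_i$. This gives the exact identity
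\begin{equation}\label{exch}
\E_m[F(\xi_i-\zeta_i)]=\E\big[\varrho F\,(\xi_i-\xi_i')\tanh(\Delta_i/2)\big].
\end{equation}

\emph{Concentration under Wiener measure.} By Lemma \ref{moments}(1), the variables $\xi_i,M_i,M_i^\pm$ have $L^{4p}$ norm at most $D2^{-n/2}$. Replacing $\tanh(\Delta_i/2)$ by $\Delta_i/2$ therefore changes $\sum_i(\xi_i-\xi_i')\tanh(\Delta_i/2)$ by at most $D2^{-n}$ in $L^p$. Three sums remain, each of $2^n$ terms with $L^p$ norm at most $D2^{-n}$.

The terms $\frac12(\xi_i-\xi_i')(M_i'-M_i)$ are independent, with means $-\E[(\xi_i-\zeta_i)M_i]$.

The terms $\frac12(\xi_i-\xi_i')(M_i^{-\prime}-M_i^-)$ are martingale differences, for the filtration that reveals the original and resampled increments block by block. To see this, let $t_i$ be the left end of $I_i$. By (\ref{product}), $M_i^-$ is a $\nu$-integral of terms
\begin{equation}\label{mode}
c(k)\cdot\int_{I_i}e^{-\omega t+ik\cdot(X_t-X_{t_i})}P_k\,dX_t ,
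\end{equation}
where $c(k)$ depends only on earlier blocks. For fixed $k$, reflect the original and resampled increments on $I_i$ in the line $\R k$. This preserves their joint law. It preserves $\xi_i$ and $\xi_i'$, since multipliers are radial. It reverses the sign of (\ref{mode}) and of its resampled version. Hence the conditional mean is zero.

In the same way, the terms containing $M_i^+$ are martingale differences when the blocks are revealed in reverse order. The BDG inequality now gives
\begin{equation}\label{conc}
\Big\|\sum_i(\xi_i-\xi_i')\tanh(\Delta_i/2)+\sum_i\E[(\xi_i-\zeta_i)M_i]\Big\|_p\le D\,2^{-n/2}.
\end{equation}
Sum (\ref{exch}) over $i$. Use Corollary \ref{transfer}, which remains valid on the enlarged space, together with (\ref{diag}), (\ref{means}) and (\ref{conc}). Since $2^n$ is of order $L^{1/6}$, we obtain (\ref{stein}).
\end{proof}

\subsection{Convergence on bounded intervals}

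Call a random variable $Y$ with values in a separable Banach space \emph{regular} if there are $\G_n$-measurable $Y_n$ with
\[
\|Y-Y_n\|_p\le Cp^C2^{-n/4}\qquad\text{for all }p\ge2,\ n\ge1 .
\]
The path $X$ is regular, by linear interpolation. So is an It\^o integral $\int\varphi(X_t,t)\,dX_t$ over either half of $[0,T]$, if $\varphi$ is bounded and Lipschitz with values in a Hilbert space; take the It\^o sums and use BDG. In these examples the constants are uniform for $T\le1$.

In the next proposition $\omega=|k|$, and $m$ is the square with $a=\sqrt\lambda\,\chi_i(\eps_ir)$ on the $i$th half of $[0,T]$, for two profiles $\chi_1,\chi_2$. We write $\kappa^{(i)}$ for the corresponding constants (\ref{kappa}). Let $m^n$ denote the case $\chi_1=\chi_2=\chi$, $\eps_1=\eps_2=2^{-6n}$.

\begin{proposition}\label{finite}
Let $\eps_1,\eps_2\to0$ in any manner. The following limits exist and do not depend on $\chi_1,\chi_2$.
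\begin{enumerate}
\item[(1)] $\mu_m\to\mu_T$ weakly, and in total variation on each $\G_n$. Moreover $\|\mu_{m^n}-\mu_T\|_{\G_n}\le C2^{-n/5}$.
\item[(2)] For regular $Y$, the sequence $Y_n$ converges $\mu_T$-almost surely. The law of $(X,Y)$ under $\mu_m$ converges to that of $(X,\lim Y_n)$ under $\mu_T$.
\item[(3)] $e^{T(\kappa^{(1)}+\kappa^{(2)})/2}\,\E e^{-U_m}\to Z_T\in(0,\infty)$.
\end{enumerate}
For $T\le1$ the convergence in (3) is uniform. So is that in (2), in the bounded Lipschitz metric, for the examples above.
\end{proposition}

\begin{proof}
Call two squares \emph{neighbours at level $n$} if Proposition \ref{compare} applies to them with $L=\Lambda=2^{6n}$, for a fixed large $B$. Then $m^n$ and $m^{n+1}$ are neighbours at level $n$. Suppose $\max\eps_i\in(2^{-6n-6},2^{-6n}]$. Then $m^n$ is joined to $m$ by a chain of neighbours of levels at least $n$, each level occurring at most twice. Indeed, first adjust the half with the larger parameter, and then decrease the other parameter by factors of at most $64$.

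Let $G$ be bounded and Lipschitz, and absorb $X$ into $Y$. At level $n$, Corollary \ref{transfer} allows us to replace $G(Y)$ by $G(Y_n)$ at a cost $Cn^C2^{-n/4}$. So by Proposition \ref{compare}, a step at level $n$ changes each of $\delta(m)$, $\mu_m|_{\G_n}$ and $\E_mG(Y)$ by at most $C2^{-n/5}$. This is summable. It proves (1), the convergence of $\delta(m)$, and the convergence of the law of $Y$.

By (1), Markov's inequality and Corollary \ref{transfer} for $m^{n+1}$,
\[
\mu_T\big(|Y_{n+1}-Y_n|>2^{-n/8}\big)\le Cn^C2^{-n/8}.
\]
Thus $Y_n$ converges almost surely. The limit law is identified by $\E_{m^n}G(Y)-\E_{\mu_T}G(Y_n)\to0$.

The logarithm of the quantity in (3) is
\[
\delta(m)+\frac12\Big[\E M_m^2-\frac{\lambda^2T}2\int_0^1(g_{\eps_1}+g_{\eps_2})\,ds\Big].
\]
By (\ref{cov}) the bracket is the sum of three terms. Two are
\[
\lambda^2\int_0^\infty\big[(T/2-s)_+-(T/2)1_{s\le1}\big]\,g_{\eps_i}(s)\,ds .
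\]
The third comes from pairs of times in different halves; the pairs at distance $s$ have weight at most $s$. By (\ref{Wbound}) all three integrands are bounded by $Cs^{-1/2}$ on a bounded interval. They converge pointwise by (\ref{cov}). Dominated convergence gives (3). All bounds used are uniform for $T\le1$.
\end{proof}

\subsection{A uniform lower bound}

\begin{proposition}\label{lower}
With $\omega_0=\min(|k|/4,1)$ and a constant $C$ independent of $\eps$,
\begin{equation}\label{lb}
H_\eps-\kappa_\eps+C\ \ge\ V+d\Gamma(\omega_0).
\end{equation}
\end{proposition}

\begin{proof}
We need a lower bound for (\ref{Hgen}) with $V=0$ and $\omega=|k|-\omega_0$. Multiply the form factor by a smooth function with values in $[0,1]$, equal to $0$ for $r\le4$ and to $1$ for $r\ge8$. By (\ref{square}) and Lemma \ref{basic}(1), this can only lower the bottom of the spectrum. Mark the resulting objects with a tilde, and put
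\[
\tilde e_\eps=\frac\lambda2\tr\tilde W_\eps(0,0),\qquad\tilde\kappa_\eps=\tilde e_\eps-\frac{\lambda^2}2\int_0^\infty\tilde g_\eps(s)\,ds .
\]
The kernel $e^{-|s|}\tilde W_\eps$ differs from $W_\eps$ only in the modes $|k|\le8$. By (\ref{Wbound}) we get $|\tilde W_\eps-W_\eps|\le C$ for $|s|\le1$, and then $|\tilde\kappa_\eps-\kappa_\eps|\le C$. It remains to bound $d_\eps=\tilde\kappa_\eps-\tilde E_\eps$ from above.

Let $\Lambda=1/\eps\ge64$. Now $\tilde K(\ell)$ is convolution with a positive measure, so its norm is the mass $\tilde Z_{\eps,\ell}$ of that measure. By Jensen's inequality, $\tilde E_\eps\le\tilde e_\eps$. The operator $\tilde H_\eps-N_{\{|k|\ge4\}}$ has dispersion $|k|-2$ on the coupled modes. By Lemma \ref{basic}(1) and Proposition \ref{stab} it is at least $\tilde e_\eps-C\log^6\Lambda$. The states $\psi_T$ contain no photons with $|k|<4$, so $\bar n\le C\log^6\Lambda$. Lemma \ref{overlap} gives
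\[
|\ell\tilde E_\eps+\log\tilde Z_{\eps,\ell}|\le C\log^6\Lambda .
\]
Write $\delta_\eps(\ell)$ for $\delta$ of the present multiplier on $[0,\ell]$. By (\ref{cov}) and (\ref{Wbound}),
\[
\log\tilde Z_{\eps,\ell}=-\ell\tilde\kappa_\eps+\delta_\eps(\ell)-\frac{\lambda^2}2\int_0^\infty\min(s,\ell)\,\tilde g_\eps(s)\,ds=-\ell\tilde\kappa_\eps+\delta_\eps(\ell)+O(\sqrt\ell).
\]
The same relations hold for $2\eps$. Proposition \ref{compare} with $L=\Lambda$ therefore gives, for $\ell\ge1$,
\[
|d_\eps-d_{2\eps}|\le C\ell^{-1/2}\log^6\Lambda+C(\ell\log\Lambda)^C\Lambda^{-1/12}.
\]
Choose $\ell$ to be a small power of $\Lambda$. The right side is then at most $C\eps^{c}$ with $c>0$. Sum over successive doublings of $\eps$, until $\eps>1/64$. In that range $d_\eps\le\tilde\kappa_\eps\le C$.
\end{proof}

\subsection{Convergence of the semigroups}

\begin{proposition}\label{strong}
The operators $S_\eps(t)=e^{-t(H_\eps-\kappa_\eps)}$ converge strongly to a strongly continuous self-adjoint semigroup $e^{-tH_*}$, which does not depend on $\chi$.
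\end{proposition}

\begin{proof}
By (\ref{lb}), $\|S_\eps(t)\|\le e^{Ct}$. It is thus enough to consider an exponential vector $\Phi=f\otimes e^{A(h)}$. Let $T=2t$, and let $m$ be as in Proposition \ref{finite}. By (\ref{expo}), $\la S_{\eps_1}(t)\Phi,S_{\eps_2}(t)\Phi\ra$ is the quantity in Proposition \ref{finite}(3) multiplied by
\begin{equation}\label{inner}
c_T\int dx\,\overline{f(x)}\;\E_m\Big[f(x+X_T)\,e^{-\int_0^TV(x+X_s)ds-i\,\Xi(x)}\Big].
\end{equation}
Let $y_i(k)$ be the integral of $(e^{-|k|s}+e^{-|k|(T-s)})\,\hat h(k)\cdot dj_s(k)$ over the $i$th half. These are regular variables with values in $L^2(\operatorname{supp}\hat h,\nu)$, and they do not depend on the cutoffs. For fixed $x$, $\Xi(x)$ is a bounded linear functional of $(y_1,y_2)$, and this functional converges in norm as $\eps_1,\eps_2\to0$. So (\ref{inner}) converges, by Proposition \ref{finite}(2) and dominated convergence in $x$.

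The limit of the inner product depends neither on how $\eps_1,\eps_2\to0$ nor on the two profiles. Hence $\|S_{\eps_1}(t)\Phi-S_{\eps_2}(t)\Phi\|\to0$. The strong limit $S(t)$ is a self-adjoint semigroup.

Now let $T\to0$ at fixed cutoffs. The quantity in Proposition \ref{finite}(3) tends to $1$, and $(\sup|X|,y_1,y_2)\to0$ in probability. By the uniformity in that proposition, the same is true of the limits. Thus $\la\Phi,S(T)\Phi\ra\to\|\Phi\|^2$, which gives strong continuity. Strong resolvent convergence follows by Laplace transformation.
\end{proof}

\section{Properties of the limit}

In the first two subsections $V$ is confining. Put $E_*=\inf\operatorname{Spec}H_*$ and $K_*(\ell)=Pe^{-\ell H_*}P$.

\subsection{Ground state}

\begin{theorem}\label{ground}
For every $\lambda>0$, $E_*$ is a simple eigenvalue of $H_*$. After conjugation by $i^N$, the normalized eigenvector $\psi_*$ can be chosen strictly positive. Moreover $\inf\operatorname{Spec}H_\eps-\kappa_\eps\to E_*$.
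\end{theorem}

\begin{proof}
\emph{Existence.} A superscript $\gamma$ refers to $H_\eps+\gamma N$, where $0<\gamma\le1$. We first show that, in operator norm,
\begin{equation}\label{normconv}
\lim_{\gamma\to0}K^\gamma_\eps(\ell)=K_\eps(\ell),\qquad\lim_{\eps\to0}e^{\ell\kappa_\eps}K_\eps(\ell)=K_*(\ell).
\end{equation}
An operator $f\mapsto\int G(\cdot,X)f(\cdot+X_\ell)\,d\mu(X)$ has norm at most $\int\sup_x|G|\,d|\mu|$. The first limit follows, since $U^\gamma\to U$ in $L^2$. For the second, replace $\int V$ in (\ref{K}) by its $\G_n$-measurable Riemann sum. Since $V$ is continuous and tends to infinity, the change in $e^{-\int V}$ tends to $0$ as $n\to\infty$, uniformly in $x$ and on compact sets of paths. Now use tightness and Proposition \ref{finite}(1),(3).

The kernel of $K^\gamma_\eps(\ell)$ is dominated by that of $e^{-\ell(-\Delta/2+V)}$, which is Hilbert--Schmidt. So all operators in (\ref{normconv}) are compact.

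By (\ref{normconv}) and Lemma \ref{basic}(1), $\limsup_{\gamma\to0}E_\eps^\gamma\le E_\eps$. By strong convergence, $\limsup_{\eps\to0}(E_\eps-\kappa_\eps)\le E_*$. Hence Lemma \ref{photons} below applies when $\eps$, and then $\gamma$, are small. Letting $\gamma\to0$ in (\ref{ov}) we obtain
\[
\|K_\eps(\ell)\|\ge e^{-C-\ell E_\eps},
\]
with $C$ independent of $\eps$ and $\ell$. Let $\eps\to0$. This gives $\|K_*(\ell)\|\ge e^{-C-\ell E_*}$, so $E_*$ is an eigenvalue by the last paragraph of the proof of Lemma \ref{overlap}. It also gives $\liminf(E_\eps-\kappa_\eps)\ge E_*-C/\ell$ for every $\ell$.

\emph{Uniqueness.} Work in the conjugated representation. There $e^{-tH_*}$ preserves positivity, as a strong limit. We use the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS}: the eigenvalue $E_*$ is simple, with a strictly positive eigenvector, provided that every set $S$ whose indicator commutes with $H_*$ is null or conull.

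Fix such an $S$, and a test field $h$ as in Section 3. Let $H'=H_*+C\ge1$. The unitary $e^{isA(h)}$ commutes with the bracket in (\ref{Hgen}). Conjugation by it adds to $H_{\rm f}$ a multiple of $s^2$, and $s$ times a field operator whose modes lie in $\operatorname{supp}\hat h$. Form inequalities between positive operators survive strong resolvent limits, so (\ref{lb}) gives
\begin{equation}\label{forms}
A(h)^2\le C_hH',\qquad e^{-isA(h)}H'e^{isA(h)}\le C_h(1+s^2)H' .
\end{equation}
Up to a smooth positive weight, $e^{isA(h)}$ acts by translation along a family of parallel lines in $Q$. By the first bound in (\ref{forms}), every vector in the form domain of $H_*$ has a version that is continuous on almost every such line.

The vector $\Phi=H'^{-1}\Phi_0$ is strictly positive almost everywhere, because $H'^{-1}$ is injective, self-adjoint and positivity preserving. By the second bound in (\ref{forms}), $\Psi=\int e^{-s^2}e^{isA(h)}\Phi\,ds$ lies in the form domain. On almost every line it is continuous and everywhere positive. The vector $1_S\Psi$ also lies in the form domain. Hence $1_S$ is almost everywhere constant on almost every line. The directions $h$ form a dense subspace, so the Gaussian zero--one law gives $S=S_0\times Q$ with $S_0\subset\R^2$.

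Now $1_{S_0}$ commutes with $K_*(1)$. By the limit of (\ref{K}), $S_0$ is invariant up to null sets under translation by $X_1$, for $\mu_1$-almost every path. The law of $X_1$ is absolutely continuous, by Proposition \ref{finite}(1). So the group of translations preserving $S_0$ has positive measure, and is therefore all of $\R^2$.
\end{proof}

It remains to prove the photon number bound used above. Splitting $e^{ik\cdot x}$ into $1$ and $e^{ik\cdot x}-1$ is the path space version of the gauge transformation in \cite{GLL}.

\begin{lemma}\label{photons}
Let $H=H_\eps+\gamma N$ with $0<\gamma\le1$, and suppose $E\le\kappa_\eps+E_*+1$. Then $\bar n\le C$, with $C$ independent of $\eps$ and $\gamma$.
\end{lemma}

\begin{proof}
Trivially $\bar n\le E/\gamma$. So by Lemma \ref{overlap}, $\Theta(t)=\|e^{-t(H-E)}\Phi_0\|$ decreases to a positive limit. By (\ref{lb}),
\begin{equation}\label{apriori}
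\la N_{\{|k|\ge4\}}\ra_T+\la|x|^2\ra_T\le C\big(\la H\ra_T-\kappa_\eps+C\big),
\end{equation}
and the right side decreases to a limit bounded independently of $\eps,\gamma$. The set $\{|k|<4\}$ has finite $\nu$-measure, and $\rho_T$ is symmetric under time reflection. By the first claim of Lemma \ref{overlap}, it is enough to bound $\limsup_T\sup_{|k|<4}\E_{\rho_T}|j^+(k)|^2$.

In this proof $X_t$ is the position of the path under $\rho_T$, and norms of random variables are in $L^2(\rho_T)$. For $I=[t_1,t_2]\subset[0,T]$ put
\[
j_I=\int_Ie^{-\omega(t-t_1)}dj_t(k),\qquad q_I=\frac{\Theta(T-t_2)}{\Theta(T)},\qquad r_I=\sup_{t\in I}\E_{\rho_T}|X_t|^2 .
\]
The Markov property and the Cauchy--Schwarz inequality give
\begin{equation}\label{rI}
r_I\le q_I\sup_{t\ge T-t_2}\la|x|^2\ra_t .
\end{equation}
Split $e^{ik\cdot X_t}$ as indicated above. The term $1$ contributes at most $3\sqrt{r_I}$ to $\|j_I\|$, by integration by parts in $t$.

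The real and imaginary parts of the other term have the form $\int_I\varphi\cdot dX$, with $\varphi$ as in Lemma \ref{basic}(3). Here $|\varphi|^2\le2|k||x|e^{-2\omega(t-t_1)}$. Since $\omega\ge|k|$, the variable $\int_I|\varphi|^2dt$ has norm at most $\sqrt{r_I}$. Let $Y_\pm=\exp(\pm\int_I\varphi\cdot dX-\frac12\int_I|\varphi|^2dt)$. Lemma \ref{basic}(3) and the Markov property give $\E_{\rho_T}Y_\pm\le q_I$. Moreover
\[
\Big|\int_I\varphi\cdot dX\Big|\le\frac12\int_I|\varphi|^2dt+\log(Y_++Y_-)\le\frac12\int_I|\varphi|^2dt+(Y_++Y_-)^{1/2}.
\]
Hence $\|j_I\|^2\le C(q_I+r_I)$.

Finally, $j^+=j_{[0,T/2]}+e^{-\omega T/2}j_{[T/2,T]}$. For the first interval $q_I\to1$, and $\limsup r_I\le C$ by (\ref{apriori}) and (\ref{rI}). For the second, $q_I$ and $r_I$ stay bounded as $T\to\infty$, while $e^{-\omega T/2}\le e^{-\gamma T/2}\to0$.
\end{proof}

\subsection{Infinite time limit, boundary conditions and mixing}

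Let $f\in L^2(\R^2)$ be nonnegative and nonzero. The point charge Gibbs measure $\rho^f_T$ on $[-T,T]$, with boundary condition $f$, is the law of $(x+X_{T+t})_{|t|\le T}$ under the probability measure proportional to
\[
f(x)\,f(x+X_{2T})\,e^{-\int_0^{2T}V(x+X_t)dt}\,dx\,d\mu_{2T}(X).
\]

\begin{theorem}\label{line}
For every $\lambda>0$, as $T\to\infty$, the measures $\rho_T^f$ converge in total variation on each bounded time interval to a probability measure $\rho$ on $C(\R,\R^2)$. This measure is independent of $f$, stationary and mixing. On an interval of length $\ell$ the law of its increments is absolutely continuous with respect to $\mu_\ell$. For bounded continuous $F_i$ and $t_1<\dots<t_n$,
\begin{equation}\label{fdd}
\E_\rho\prod_iF_i(X_{t_i})=\big\la\psi_*,F_1e^{-(t_2-t_1)(H_*-E_*)}F_2\cdots F_n\psi_*\big\ra .
\end{equation}
\end{theorem}

\begin{proof}
Let $\pi^\eps_\ell$ be $e^{\ell\kappa_\eps}$ times the measure $\pi_\ell$ for $H_\eps$. By Lemma \ref{basic}(2) and (\ref{lb}), $\pi_\ell^\eps[\Phi,\Psi]$ has total variation at most $e^{C\ell}\|\Phi\|\|\Psi\|$. For exponential vectors it converges weakly, as in (\ref{inner}), to a measure absolutely continuous with respect to $dx\,d\mu_\ell$. By the uniform bound this extends to all $\Phi,\Psi$. The limit $\pi^*_\ell[\Phi,\Psi]$ obeys the same bound.

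For $\eps>0$ the Markov property says that $\pi^\eps_{s+\ell+t}[\Phi,\Psi]$, restricted to $[s,s+\ell]$, equals $\pi^\eps_\ell[S_\eps(s)\Phi,S_\eps(t)\Psi]$. By Proposition \ref{strong} this passes to the limit. The measure $\rho_T^f$ is the normalization of $\pi^*_{2T}[\Phi,\Phi]$ with $\Phi=f\otimes\Omega$. By Theorem \ref{ground}, $e^{-t(H_*-E_*)}\Phi$ converges to a positive multiple of $\psi_*$. Hence the restriction of $\rho^f_T$ to any interval of length $\ell$ converges in total variation to $e^{\ell E_*}\pi_\ell^*[\psi_*,\psi_*]$.

These limits are consistent and define a stationary measure $\rho$. Formula (\ref{fdd}) follows from its counterpart for $\pi^\eps_\ell[\psi_*,\psi_*]$ by strong convergence. It implies mixing, since $e^{-t(H_*-E_*)}$ converges strongly to the projection onto $\psi_*$.
\end{proof}

\subsection{Typical paths}

We finally show that the charge can be read off from any piece of a typical path.

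\begin{theorem}\label{singular}
For each $T>0$, the measures $\mu_T$ for different $\lambda>0$ are mutually singular, and all are singular to Wiener measure. The same holds for the increments under $\rho$ on any time interval.
\end{theorem}

\begin{proof}
Let $\eps=2^{-6n}$, $L=2^{n/10}$, $\chi_\eps=\chi(\eps\,\cdot)$ and $\beta_n(r)=\sum_{L\le R\le L^2}\phi(r/R)^2$. Put
\[
G_n=M_{\beta_n\chi_\eps^2},\qquad v_n=\E G_n^2,\qquad c_n=\E[G_nM_{\chi_\eps^2}].
\]
None of these depends on $\lambda$. Since $\tr(P_kP_{k'})\ge0$ and $0\le\beta_n\le1$, formula (\ref{cov}) gives $c_n\ge v_n$. For large $n$, consider a shell $R\le|k|<2R$ on which $\beta_n=1$. Pairs $k,k'$ in this shell contribute at least $cT$ to $v_n$: the momentum integral is of order $R^2$, and the time integral is at least $cTR^{-2}$. The number of such shells is of order $n$, so $v_n\to\infty$.

For $|s|\le\lambda/2$, the multiplier $(\lambda+s\beta_n)\chi_\eps^2$ is a square with cutoff $1/\eps$. It differs from $m^n$ by an element of $\M(L,1/\eps)$. By Proposition \ref{compare}, uniformly in $s$,
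\[
\log\E_{m^n}e^{-sG_n}=s\lambda c_n+\tfrac12s^2v_n+o(1).
\]
Taking $s=\pm v_n^{-1/2}$ shows that $(G_n+\lambda c_n)/\sqrt{v_n}$ is tight under $\mu_{m^n}$.

In the iterated integral defining $G_n$, round down to multiples of $T2^{-n}$ all times in the integrands and in the inner upper limit. This gives a $\G_n$-measurable variable $G_n'$. By BDG, the error for a single $k$ has $L^p$ norm at most $Cp^C(1+|k|)2^{-n/2}$. Integrating over $|k|\le2L^2$ gives $\|G_n-G_n'\|_p\le Cp^C2^{-n/10}$.

By Corollary \ref{transfer} and Proposition \ref{finite}(1), $(G_n'+\lambda c_n)/\sqrt{v_n}$ is tight under $\mu_T$. Therefore $G_n'/c_n\to-\lambda$ in $\mu_T$-probability. Under Wiener measure the same variables tend to $0$. Passing to almost surely convergent subsequences proves the first statement. The second follows from Theorem \ref{line}.
\end{proof}

\end{document}
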